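\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsfonts}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\bE{{\mathbf{E}}}
\def\cA{{\cal A}}
\def\cN{{\cal N}}
\def\cP{{\cal P}}
\def\cS{{\cal S}}
\def\cT{{\cal T}}
\def\cU{{\cal U}}
\def\cV{{\cal V}}
\def\Ker{\mathop{\hbox{\rm Ker}}}
\def\qed{\ \hfill$\square$\par\smallskip}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]

\title{On the Square Root Barrier for Verifiable Sufficient Conditions in Compressed Sensing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the {\sl certification problem} of Compressed Sensing: to verify efficiently that a given $m\times n$ matrix allows $\ell_1$ recovery of all $s$-sparse signals. If the matrix obeys the same Restricted Eigenvalue inequality as a Gaussian one, recovery succeeds up to $s$ of order $m/\ln n$, while the Linear Programming condition of Juditsky and Nemirovski certifies $s$ of order $\sqrt{m/\ln n}$ and never more than $\sqrt m$. We prove that every efficiently verifiable condition suffers this loss, unless the randomized Exponential Time Hypothesis fails. Under this worst-case assumption, no polynomial time algorithm can tell such matrices from matrices which map two different $O(1)\sqrt{m}\ln n$-sparse signals to the same point. With sparsity $m^{1/2+\epsilon}$, the result holds for $n$ polynomial in $m$. We also find the exact exponents of approximability for the level of goodness and the spark (factor $m^{1-o(1)}$), and for the radius of a section of the cross-polytope of codimension $m$ (factor $m^{1/4-o(1)}$). The main tool is a low degree test for bivariate polynomials which tolerates lists much longer than the number of test points.
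\end{abstract}

\section{Introduction}
Consider an $m\times n$ sensing matrix $A$ and an $s$-sparse signal $x\in\R^n$, that is, one with no more than $s$ nonzeros. Compressed Sensing estimates $x$ from $Ax$ by solving $\min_w\{\|w\|_1:Aw=Ax\}$. The matrix is {\sl $s$-good} when, for every such signal, this program has $x$ as its only solution. Let $\|x\|_{t,p}$ denote the $\ell_p$-norm of the $t$ entries of $x$ that are largest in magnitude. Then $s$-goodness is equivalent to the nullspace property
\begin{equation}\label{nsp}
\|x\|_{s,1}<\tfrac12\|x\|_1\quad\hbox{for all } x\in\Ker A\setminus\{0\}.
\end{equation}
Juditsky and Nemirovski \cite{JN} gave a sufficient condition for (\ref{nsp}) which can be checked by Linear Programming:
\begin{equation}\label{lp}
\alpha(A):=\min_{Y\in\R^{m\times n}}\|I_n-Y^TA\|_\infty<{1\over 2s},
\end{equation}
where $\|\cdot\|_\infty$ is the largest magnitude of an entry. Juditsky, K{\i}l{\i}n\c{c} Karzan and Nemirovski \cite{JKN} based on (\ref{lp}) their method for the {\sl synthesis problem}, in which one selects few rows of a given matrix to form an $s$-good submatrix. Verifiability has a price here. For $n\ge 2m$ one has $\alpha(A)\ge 1/(2\sqrt m)$ \cite[Proposition 3.4]{JKN}, so (\ref{lp}) cannot certify $s\ge\sqrt m$.

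Typical matrices are far better than this. Call $A$ {\sl $\kappa$-regular} if its columns have Euclidean norms at most $2$ and
\begin{equation}\label{reg}
\|x\|_2\le\kappa\left[\|Ax\|_2+\sqrt{\ln n\over m}\,\|x\|_1\right]\quad\hbox{for all }x\in\R^n.
\end{equation}
This is the Restricted Eigenvalue inequality which a normalized Gaussian matrix satisfies, with high probability and with an absolute constant $\kappa$ \cite{RWY}. By (\ref{nsp}), a $\kappa$-regular matrix is $s$-good for all $s<m/(4\kappa^2\ln n)$. When $n\ge m^2$, no matrix does better by more than a constant factor \cite{FPRU}. Further, Linear Programming duality gives
\begin{equation}\label{dual}
\alpha(A)=\max\{\|x\|_\infty:\;Ax=0,\;\|x\|_1\le1\},
\end{equation}
so on a $\kappa$-regular matrix (\ref{lp}) certifies all $s<(2\kappa)^{-1}\sqrt{m/\ln n}$. This is the square root of the true level of goodness, and leads to the following question:
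\begin{quotation}
{\em Is there an efficiently verifiable sufficient condition for $s$-goodness which, on all $O(1)$-regular matrices, certifies values of $s$ essentially larger than $\sqrt m$?}
\end{quotation}

The worst-case hardness results in the literature do not reach this gap. Exact evaluation of the nullspace, Restricted Isometry and Restricted Eigenvalue constants is NP-hard \cite{TP,BDMS,DF}. The Restricted Isometry parameters are NP-hard to approximate within some constant factor \cite{Weed}, and within every constant factor under the Small Set Expansion Hypothesis \cite{NW}. The {\sl spark} of $A$, which is the least number of nonzeros in a nonzero vector of $\Ker A$, is hard to approximate within $n^{c/\ln\ln n}$ unless NP has randomized subexponential algorithms \cite{BGLR}. The $\ell_1$--$\ell_2$ distortion of a subspace is hard to approximate within $2^{\ln^{1-\epsilon}n}$ unless NP has randomized quasi-polynomial algorithms \cite{Bh}. The evidence for a barrier located at $\sqrt m$ concerns certification of Restricted Isometry. It rests on average-case assumptions of planted clique type \cite{KZ,WBP}, or on the low degree method \cite{DKWB}. We are not aware of an earlier derivation of the barrier from a worst-case assumption.

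In this paper we answer the question in the negative, assuming the randomized Exponential Time Hypothesis (rETH), which says that 3SAT requires exponential time. Call $A$ {\sl $s$-degenerate} if $Ax=Ax'$ for two different $s$-sparse vectors. For such a matrix no method at all recovers every $s$-sparse signal. Under rETH, with an absolute constant $\kappa$, we prove the following.
\begin{enumerate}
\item No polynomial time algorithm distinguishes $\kappa$-regular matrices from $\kappa\sqrt m\ln n$-degenerate ones. Thus on the class of $\kappa$-regular matrices {\sl the guarantee of (\ref{lp}) is optimal among all efficiently verifiable conditions, up to a factor $O(1)\ln^{3/2}n$.} If $\kappa\sqrt m\ln n$ is replaced with $m^{1/2+\epsilon}$, each polynomial time algorithm fails already for $n$ polynomial in $m$.
\item No polynomial time algorithm distinguishes $m/(\kappa\ln n)$-good matrices from $m^\epsilon$-degenerate ones. Hence neither the level of goodness nor the spark can be approximated within $m^{1-\epsilon}$.
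\item The Euclidean radius of $\{x\in\Ker A:\|x\|_1\le1\}$ cannot be approximated within $m^{1/4-\epsilon}$, whereas $\alpha(A)$ approximates it within $O(1)m^{1/4}$. The optimal value of the synthesis problem cannot be approximated within $n^{1-\epsilon}$.
\end{enumerate}

The columns of our matrices are indexed by candidates for the restrictions of a bivariate polynomial, and of its derivatives, to horizontal and vertical lines. The main step, Proposition \ref{structure}, shows that in a large collection of such candidates almost all agreements come from genuine bivariate polynomials. Several ingredients are borrowed. Comparing rows with columns is the low degree test analyzed in \cite{PS}, and writing consistency of labels as linear equations goes back to \cite{ABSS}. Interpolating a differential equation and descending along its separants is the method of Kopparty \cite{Kop} and of Kalev and Ta-Shma \cite{KT}; part (i) of Proposition \ref{structure} is in essence the expansion theorem of \cite{KT} in characteristic zero. Passing the vanishing of a polynomial from one curve to another is a device of incidence geometry \cite{GK,GZ}. The passage from expansion to the nullspace property adapts an idea of \cite{BGIKS}.

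Throughout, $O(1)$ stands for a positive absolute constant, and fractional sparsity levels are rounded down.

\section{Sensing matrices built from polynomials}\label{sec2}
In this section we fix integers $r,\sigma\ge2$ and two sets $\cU,\cV\subset\R$ with $k$ elements each. We denote by $\cP$ the space of real polynomials $Z(U,V)$ of degree less than $r$ in each variable.

A {\sl left strip} is a pair $(u,f)$, where $u\in\cU$ and $f=(f_0,...,f_{\sigma-1})$ is a tuple of real polynomials in $V$ of degree less than $r$. A {\sl right strip} is a pair $(v,g)$, where $v\in\cV$ and $g=(g_0,...,g_{\sigma-1})$ is a similar tuple of polynomials in $U$. We attach to them the $\sigma\times\sigma$ matrices of derivatives
$$
J_f(V)=\big[f_i^{(j)}(V)\big]_{0\le i,j<\sigma},\qquad J_g(U)=\big[g_j^{(i)}(U)\big]_{0\le i,j<\sigma}.
$$
The {\sl cells} of $(u,f)$ are the $k$ triples $(u,v,J_f(v))$, $v\in\cV$. The cells of $(v,g)$ are the $k$ triples $(u,v,J_g(u))$, $u\in\cU$.

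A finite family $\Lambda$ of strips defines a matrix $B=B(\Lambda)$, whose columns are indexed by the strips and whose rows are indexed by their cells. If $c$ is a cell of $\lambda$, then $B_{c\lambda}=1$ for a left strip and $B_{c\lambda}=-1$ for a right strip. All other entries are zero, so every column has Euclidean norm $\sqrt k$.

Each $Z\in\cP$ has $2k$ strips of its own, given by $f_i=\partial_U^iZ(u,\cdot)$ for $u\in\cU$ and $g_j=\partial_V^jZ(\cdot,v)$ for $v\in\cV$. Its left strips and its right strips cover the same $k^2$ cells, once each. Therefore
\begin{equation}\label{degen}
\hbox{if $\Lambda$ contains all strips of some $Z\in\cP$, then $B(\Lambda)$ is $k$-degenerate.}
\end{equation}
Our goal in this section is a robust converse to (\ref{degen}).

\subsection{A low degree test for long lists}
Let $P$ be a real polynomial in $W_0,...,W_{\sigma-1}$, and let $\varphi$ be an element of a commutative $\R$-algebra equipped with a derivation. We write $P[\varphi]=P(\varphi,\varphi',...,\varphi^{(\sigma-1)})$. The {\sl separant} of a nonconstant $P$ is $\partial P/\partial W_e$, where $e$ is the largest index such that $P$ depends on $W_e$. We need a standard fact with explicit degree bounds.
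\begin{lemma}\label{ode}
Let $Q$ be nonconstant, of degree at most $d$, with separant $S$. There are polynomials $R_0,R_1,...$ in $W_0,...,W_{\sigma-1}$, with $\deg R_j\le1+2j(d-1)$, such that in every algebra as above
\begin{equation}\label{recon}
Q[\varphi]=0\quad\Rightarrow\quad S[\varphi]^{2j}\varphi^{(j)}=R_j[\varphi]\quad\hbox{for all }j\ge0.
\end{equation}
\end{lemma}
The proof is given in Appendix \ref{appa}.

For $T\ge1$ put
\begin{equation}\label{rho}
d(T)=\left\lceil\sigma(3Tr\sigma)^{1/(\sigma-1)}\right\rceil,\qquad\rho(T)=5\sigma r^3d(T)^2.
\end{equation}
For large $\sigma$, the quantity $\rho(T)$ grows like a small power of $T$. The next result is therefore informative even when $T$ is a large power of $k$.

\begin{proposition}\label{structure}
Let $\cS$ be a set of at most $T$ strips. For each strip of $\cS$ one can declare at most $\rho(T)$ of its cells {\rm exceptional}, and the rest {\rm ordinary} for this strip, so that the following holds.
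\begin{itemize}
\item[(i)] A cell is ordinary for at most one left strip and at most one right strip.
\item[(ii)] For every right strip $\lambda\in\cS$ there is $Z\in\cP$ with this property: if some cell is ordinary both for $\lambda$ and for a left strip $(u,f)\in\cS$, then $f_0=Z(u,\cdot)$.
\end{itemize}
\end{proposition}
{\bf Proof.} We assume $\cS\ne\emptyset$, and set $d=d(T)$ and $\rho_0=4\sigma r^3d^2$.

{\sl Step 1: levels.} Choose $\theta\in\R^\sigma$ such that the map $h\mapsto\sum_i\theta_ih_i$ is injective on the finitely many tuples of polynomials occurring in $\cS$. A strip with matrix $J$ gives three polynomial curves in $\R^\sigma$, all of degree less than $r$:
$$
\begin{array}{l|c|c}
&\hbox{left strip }(u,f)&\hbox{right strip }(v,g)\\ \hline
\hbox{first curve (row $0$ of $J$)}&(f_0^{(j)})_{j<\sigma}&g\\
\hbox{second curve (column $0$ of $J$)}&f&(g_0^{(i)})_{i<\sigma}\\
\hbox{third curve}&\theta^TJ_f&J_g\theta
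\end{array}
$$
Vanishing on one curve imposes at most $dr$ linear conditions on a polynomial of degree at most $d$. By (\ref{rho}), ${d+\sigma\choose\sigma}>(d/\sigma)^\sigma\ge3Tdr$. Hence some nonzero polynomial $Q_0$ of degree at most $d$ vanishes on all the curves. Let $Q_{\ell+1}$ be the separant of $Q_\ell$; this sequence ends with a nonzero constant.

The {\sl level} of a curve is the least $\ell$ such that $Q_{\ell+1}$ does not vanish identically on it. A value of the parameter of the curve is {\sl singular} if $Q_{\ell+1}$ vanishes at the corresponding point. There are at most $dr$ singular values. At a nonsingular value, $Q_{\ell+1}$ is the first polynomial of the sequence which is nonzero at the point. Consequently,
\begin{quote}
$(*)$ {\sl two curves passing through the same point, at values of the parameter which are nonsingular for them, have the same level.}
\end{quote}
Call a cell {\sl nonsingular} for its strip if the corresponding value of the parameter is nonsingular for all three curves. A strip has at most $3dr$ other cells, and we declare them exceptional.

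{\sl Step 2: proof of (i).} Suppose that a cell $(u,v,J)$ is nonsingular for left strips $(u,f)$ and $(u,h)$. Put $\varphi=\sum_i\theta_if_i$ and $\psi=\sum_i\theta_ih_i$. The third curves of the two strips are $(\varphi^{(j)})_{j<\sigma}$ and $(\psi^{(j)})_{j<\sigma}$. They agree at $v$, so by $(*)$ they have the same level $\ell$. Thus $Q_\ell[\varphi]=Q_\ell[\psi]=0$ and $Q_{\ell+1}[\varphi](v)=Q_{\ell+1}[\psi](v)\ne0$. By (\ref{recon}), all derivatives of $\varphi$ and $\psi$ agree at $v$. Hence $\varphi=\psi$, and so $f=h$. The same argument applies to right strips.

{\sl Step 3: pruning.} Form a bipartite graph on $\cS$ by joining a left strip and a right strip when they share a cell which is nonsingular for both. Two such strips share at most one cell, and by Step 2 different edges correspond to different cells. In particular, the neighbors of a left strip have distinct positions $v$, and the neighbors of a right strip have distinct positions $u$.

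As long as the graph has a vertex of degree at most $\rho_0$, remove it, and declare the cells of its remaining edges exceptional for it. Each strip now has at most $3dr+\rho_0\le\rho(T)$ exceptional cells. Let $\Gamma$ be the graph that is left. All its degrees exceed $\rho_0$, and a cell which is ordinary for two strips is an edge of $\Gamma$. So it suffices to prove (ii) for the right strips in $\Gamma$ and their neighbors in $\Gamma$.

From now on we work in one connected component of $\Gamma$. By $(*)$, all its first curves have the same level $\ell$, and all its second curves have the same level $\tilde\ell$. Let $Q=Q_\ell$, $S=Q_{\ell+1}$, $\tilde Q=Q_{\tilde\ell}$ and $\tilde S=Q_{\tilde\ell+1}$. Let $R_j$ and $\tilde R_j$ be given by Lemma \ref{ode} for $Q$ and $\tilde Q$. Whenever $(u,f)$ and $(v,g)$ are adjacent, we have
\begin{equation}\label{facts}
Q(g(U))\equiv0,\qquad \tilde Q[g_0]\equiv0,\qquad S(g(u))\ne0,\qquad\tilde S(f(v))\ne0.
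\end{equation}

{\sl Step 4: two identities for left strips.} Let $\cA=\R[\tau]/(\tau^\sigma)$. For a left strip $(u,f)$, define
$$
F(V)=\sum_{i<\sigma}f_i(V)\,\tau^i/i!\ \in\cA[V].
$$
If $(v,g)$ is a neighbor, the equality $J_f(v)=J_g(u)$ says exactly that
\begin{equation}\label{meet}
F^{(j)}(v)=g_j(u+\tau)\quad\hbox{in }\cA,\qquad0\le j<\sigma.
\end{equation}
So $Q[F](v)=Q(g(u+\tau))=0$. This holds for more than $\rho_0$ real values of $v$, while the degree of $Q[F]$ in $V$ is at most $dr$. Considering each power of $\tau$ separately, we obtain
\begin{equation}\label{id1}
Q[F]=0\quad\hbox{in }\cA[V].
\end{equation}
Next, let $E$ be either $\tilde Q$ or $\tilde R_r$, so that $\deg E\le2rd$. Every right strip satisfies $E[g_0]\equiv0$, by (\ref{facts}), (\ref{recon}) and $g_0^{(r)}=0$. Hence $E(f(v))=E[g_0](u)=0$ for every neighbor $(v,g)$ of $(u,f)$. Since $E(f(V))$ has degree at most $2r^2d\le\rho_0$, we get
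\begin{equation}\label{id2}
E(f(V))\equiv0,\qquad E\in\{\tilde Q,\tilde R_r\}.
\end{equation}

{\sl Step 5: construction of $Z$.} Fix a right strip $(v,g)$ and put
$$
Z(U,V)=\sum_{j<r}{R_j(g(U))\over S(g(U))^{2j}}\,{(V-v)^j\over j!}.
$$
This is a polynomial in $V$ whose coefficients are rational functions of $U$. Let $(u,f)$ be a neighbor of $(v,g)$. By (\ref{facts}), $S(g(u+\tau))$ is invertible in $\cA$. By (\ref{id1}) we may apply (\ref{recon}) to $F$ in the algebra $\cA[V]$. Setting $V=v$ and using (\ref{meet}), we find
$$
F^{(j)}(v)={R_j(g(u+\tau))\over S(g(u+\tau))^{2j}}\quad\hbox{for all }j\ge0.
$$
Taylor's formula now gives $F(V)=Z(u+\tau,V)$, that is,
\begin{equation}\label{onZ}
f_i=\partial_U^iZ(u,\cdot),\qquad0\le i<\sigma.
\end{equation}

It remains to show that $Z\in\cP$. Let $\Delta=S(g(U))^{2r}$. Both $\Delta$ and $\Delta Z$ are polynomials of degree at most $2r^2d$ in $U$. So for $i<\sigma$, $\Delta^\sigma\partial_U^iZ$ is a polynomial of degree at most $2\sigma r^2d$ in $U$. Take $E$ as in (\ref{id2}), and form $E[Z]$ with respect to the derivation $\partial_U$. Then $\Delta^{2\sigma rd}E[Z]$ is a polynomial of degree at most $4\sigma r^3d^2=\rho_0$ in $U$. By (\ref{onZ}) and (\ref{id2}), it vanishes identically in $V$ at the positions $u$ of all neighbors of $(v,g)$. There are more than $\rho_0$ such positions. Therefore $\tilde Q[Z]=\tilde R_r[Z]=0$, and (\ref{recon}), applied in the field $\R(U,V)$, yields
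$$
\tilde S[Z]^{2r}\,\partial_U^rZ=0.
$$
For any neighbor $(u,f)$ we have $\tilde S[Z](u,v)=\tilde S(f(v))\ne0$. Hence $\partial_U^rZ=0$, and $Z\in\cP$. \qed

\subsection{The Restricted Eigenvalue inequality}
Let $\Lambda$ be a finite family of strips. We say that $Z\in\cP$ {\sl misses} $u\in\cU$ if $\Lambda$ contains no left strip $(u,f)$ with $f_0=Z(u,\cdot)$.
\begin{proposition}\label{re}
Let $\gamma\in(0,1]$, and suppose that every $Z\in\cP$ misses at least $\gamma k$ points of $\cU$. Let $t$ be a positive integer such that $\rho:=\rho(5tk)\le\gamma k/2$. Then for $B=B(\Lambda)$, $p\in\{1,2\}$ and all $x$,
\begin{equation}\label{reB}
\|x\|_{t,p}\le{6\,t^{1/p-1/2}\over\sqrt{\gamma k}}\,\|Bx\|_2+{8\rho\over\gamma k}\,\|x\|_1.
\end{equation}
\end{proposition}
{\bf Proof.} Let $\cT_L$ consist of the $t$ left strips with the largest $|x_\lambda|$, or of all left strips if there are fewer than $t$. Define $\cT_R$ in the same way for right strips. Let $\cN$ be the set of cells of the strips in $\cT_L\cup\cT_R$, so that $|\cN|\le2tk$. Let $\cS\supset\cT_L\cup\cT_R$ be the set of strips of $\Lambda$ with more than $\rho$ cells in $\cN$.

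We claim that $|\cS|\le4tk$. Otherwise, apply Proposition \ref{structure} with $T=5tk$ to any $4tk+1$ strips of $\cS$. Each of them has an ordinary cell in $\cN$, and a cell is ordinary for at most two of them. This contradicts $|\cN|\le2tk$.

We can therefore apply Proposition \ref{structure} to all of $\cS$. For $c\in\cN$, let $\xi_c$ be the entry of $x$ at the left strip of $\cS$ for which $c$ is ordinary, and let $\xi_c=0$ if there is no such strip. Define $\eta_c$ in the same way for right strips. A strip in $\cS$ has at most $\rho$ exceptional cells, and a strip outside $\cS$ has at most $\rho$ cells in $\cN$. Hence
\begin{equation}\label{split}
(Bx)_c=\xi_c-\eta_c+e_c\quad(c\in\cN),\qquad\sum_{c\in\cN}|e_c|\le\rho\|x\|_1.
\end{equation}

Let $\lambda\in\cT_R$, and let $Z$ be given by Proposition \ref{structure}(ii). Let $\cN_\lambda$ consist of the ordinary cells of $\lambda$ whose position $u$ is missed by $Z$. Then $|\cN_\lambda|\ge\gamma k/2$, and on $\cN_\lambda$ we have $\xi_c=0$ and $\eta_c=x_\lambda$. Averaging (\ref{split}) over $\cN_\lambda$ gives
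\begin{equation}\label{aver}
|x_\lambda|\le\Big[{2\over\gamma k}\sum_{c\in\cN_\lambda}(Bx)_c^2\Big]^{1/2}+{2\over\gamma k}\sum_{c\in\cN_\lambda}|e_c|.
\end{equation}
The sets $\cN_\lambda$ are disjoint by Proposition \ref{structure}(i). So the $\ell_p$-norm of $x$ on $\cT_R$ is at most
$$
\Theta:=t^{1/p-1/2}\sqrt{2\over\gamma k}\,\|Bx\|_2+{2\rho\over\gamma k}\,\|x\|_1.
$$

For $\lambda\in\cT_L$, let $\cN_\lambda$ be the set of all its ordinary cells. These sets are disjoint and have at least $k/2$ elements each. Now (\ref{aver}) holds with the additional term $\omega_\lambda=|\cN_\lambda|^{-1}\sum_{c\in\cN_\lambda}|\eta_c|$ on the right. We have
$$
\sum_{\lambda\in\cT_L}\omega_\lambda^p\le{2\over k}\sum_{\lambda\in\cT_L}\sum_{c\in\cN_\lambda}|\eta_c|^p\le2\sum_{\lambda\in\cT_R}|x_\lambda|^p\le2\Theta^p.
$$
The second inequality holds because the double sum has at most $tk$ terms, and each right strip accounts for at most $k$ of them. Thus the $\ell_p$-norm of $x$ on $\cT_L$ is at most $3\Theta$. We conclude that $\|x\|_{t,p}\le4\Theta$, which implies (\ref{reB}). \qed

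\section{Limits of verifiable conditions}\label{sec3}
Our complexity assumption is the following.
\begin{quote}
{\bf rETH.} {\sl There is $\beta>0$ such that no bounded error randomized algorithm decides satisfiability of 3CNF formulas with $N$ clauses in time $O(2^{\beta N})$.}
\end{quote}
By the Sparsification Lemma \cite{IPZ}, this is equivalent to the usual statement in terms of the number of variables.

A {\sl constraint system} consists of variables ranging over a finite alphabet and a nonempty list of constraints, each involving one or two variables. It is {\sl feasible} if some assignment satisfies all constraints, and {\sl $\gamma_0$-infeasible} if every assignment violates at least a fraction $\gamma_0$ of them. We use two known PCP theorems. There is an absolute constant $\gamma_0\in(0,1)$ such that, for large $N$, a 3CNF formula with $N$ clauses can be converted deterministically into a constraint system which is feasible if the formula is satisfiable and $\gamma_0$-infeasible otherwise. This can be done in either of two ways.
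\begin{description}
\item[P1] (Guruswami, Lin, Ren, Sun and Wu \cite[Theorems 1.2 and 1.8]{GLRSW}). For each sufficiently large fixed $K$, the system has at most $K$ variables and $K$ constraints, and its alphabet has size at most $2^{N/K^{3/4}}$. The running time is $2^{O(1)N/K^{3/4}}$. (In \cite{GLRSW} this is proved with $K^{1-o(1)}$ in place of $K^{3/4}$.)
\item[P2] (Dinur \cite{Dinur}). The system has at most $N\ln^{O(1)}N$ variables and constraints, and its alphabet has size $O(1)$. The running time is polynomial in $N$.
\end{description}
In what follows $\gamma=\gamma_0/8$.

\subsection{Encoding constraints by congruences}
If $Z$ has integer coefficients and $u\equiv a\pmod{\pi}$, then $Z(u,\cdot)$ determines $Z(a,\cdot)$ modulo $\pi$. With two different primes, one left strip can thus read two variables of a constraint system.
\begin{proposition}\label{encode}
Let $r\ge2/\gamma_0$ be a prime, let $\sigma\ge2$, and let $k\ge\max[r^2,O(1)]$ be a power of $4$. Consider a constraint system with at most $r^2$ variables, at most $k/2$ constraints, and an alphabet of size at most $k^r$. One can build sets $\cU,\cV$ of size $k$ and a family $\Lambda$ of $n$ strips, in time $n^{O(1)}$, such that
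\begin{equation}\label{size}
k^{5\sigma r^2}\le n\le k^{6\sigma r^2}
\end{equation}
and the following holds.
\begin{itemize}
\item[(i)] If the system is feasible, then $B(\Lambda)$ is $k$-degenerate.
\item[(ii)] If it is $\gamma_0$-infeasible, then every $Z\in\cP$ misses at least $\gamma k$ points of $\cU$.
\end{itemize}
\end{proposition}
{\bf Proof.} Adding idle variables, identify the variables with the points of the plane $\F_r^2$. Two distinct points determine one of $r+1$ directions. Choose a direction determined by at most a fraction $1/(r+1)\le\gamma_0/2$ of the constraints, and delete these constraints. Let $q$ constraints remain. A feasible system stays feasible, and a $\gamma_0$-infeasible one becomes $\gamma_0/2$-infeasible. Index the variables by pairs $(a,i)\in\{1,...,r\}^2$, where $i$ numbers the lines of the chosen direction. If a remaining constraint involves two distinct variables $(a,i)$ and $(a',i')$, then $i\ne i'$.

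By Chebyshev's estimates, for large $k$ there are $r\le\sqrt k$ distinct primes $\pi_1,...,\pi_r$ in $(k,2k)$. Identify the alphabet with a subset $\Sigma$ of $\{0,...,k-1\}^r$. For each $i$ we view $\Sigma$ as a set of polynomials in $V$ of degree less than $r$ over $\F_{\pi_i}$.

Let $\cV=\{1,...,k\}$. The set $\cU$ consists of $1,...,k/2$ and of $k/2$ further integers. The latter are allotted to the constraints as evenly as possible, so that each constraint receives at least $k/(4q)$ of them. An integer $u$ allotted to a constraint is chosen so that $u\equiv a\pmod{\pi_i}$ for each variable $(a,i)$ of that constraint. By the Chinese Remainder Theorem there are at least $k$ such integers in $[1,4k^3]$. So all elements of $\cU$ can be chosen distinct and in this range.

The family $\Lambda$ consists of all strips whose polynomials have integer coefficients of magnitude at most $k^{5r}$, subject to one restriction. If $u$ is allotted to a constraint, we keep $(u,f)$ only if, for the variables $(a,i)$ of this constraint, the residues $f_0\bmod\pi_i$ belong to $\Sigma$ and satisfy the constraint. Then $n$ lies between $k(2k^{5r}+1)^{\sigma r}$ and twice this number, which gives (\ref{size}).

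(i) Let $z$ be a satisfying assignment. Interpolation in $U$ over each $\F_{\pi_i}$, followed by the Chinese Remainder Theorem, gives $Z\in\cP$ with integer coefficients in $[0,(2k)^r]$ such that $Z(a,\cdot)\equiv z(a,i)\pmod{\pi_i}$ for all $(a,i)$. The coefficients of its strips are at most
$$
r!\,(2k)^r(4k^3)^r\le(8rk^4)^r\le k^{5r}.
$$
Its left strips meet the restriction, since $Z(u,\cdot)\equiv Z(a,\cdot)$ modulo $\pi_i$ whenever $u\equiv a$. So (\ref{degen}) applies.

(ii) Let $Z\in\cP$. If $Z$ misses more than $k/2-r$ of the points $1,...,k/2$, we are done. Otherwise $Z(u,\cdot)$ has integer coefficients for $r$ of these points. By the Lagrange formula, the coefficients of $Z$ are then rational, and all prime factors of their denominators are less than $k$. Hence $Z$ can be reduced modulo each $\pi_i$. Let $z(a,i)$ be $Z(a,\cdot)\bmod\pi_i$ if this residue is in $\Sigma$, and an arbitrary element of $\Sigma$ otherwise. If $u$ is allotted to a constraint and is not missed by $Z$, then $z$ satisfies that constraint. Since $z$ violates at least $\gamma_0q/2$ constraints, $Z$ misses at least $(\gamma_0q/2)\cdot k/(4q)=\gamma k$ points. \qed

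\subsection{Reducing the number of rows}\label{rows}
Let $B$ be the matrix of Proposition \ref{encode}, and let $m\le n$ be a power of $4$. We set
$$
A=(mk)^{-1/2}GB,
$$
where $G$ has $m$ rows and independent entries equal to $\pm1$ with probabilities $1/2$. The entries of $A$ are rational numbers with $O(1)\ln n$ bits. By the matrix deviation inequality \cite{LMPV}, every bounded set $\Omega$ satisfies
$$
\bE\Big\{\sup_{y\in\Omega}\big|\,\|Gy\|_2-\sqrt m\,\|y\|_2\big|\Big\}\le O(1)\,\bE\Big\{\sup_{y\in\Omega}|\zeta^Ty|\Big\},
$$
where $\zeta$ is a standard Gaussian vector. Take $\Omega=\{k^{-1/2}Bx:\|x\|_1\le1\}$. This is the convex hull of $2n$ unit vectors, so the last expectation is at most $\sqrt{2\ln(2n)}$. By Markov's inequality, with probability at least $0.99$,
\begin{equation}\label{dev}
\left|\,\|Ax\|_2-k^{-1/2}\|Bx\|_2\right|\le c_0\sqrt{\ln n\over m}\,\|x\|_1\quad\hbox{for all }x,
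\end{equation}
where $c_0$ is an absolute constant. Combining this with Propositions \ref{re} and \ref{encode}, we obtain the following alternative.
\begin{quote}
{\sl If the system is feasible, then $A$ is $k$-degenerate. If it is $\gamma_0$-infeasible, (\ref{dev}) holds and $\rho=\rho(5tk)\le\gamma k/2$, then for $p\in\{1,2\}$ and all $x$}
\begin{equation}\label{master}
\|x\|_{t,p}\le c_1t^{{1\over p}-{1\over2}}\left[\|Ax\|_2+\sqrt{\ln n\over m}\,\|x\|_1\right]+{c_1\rho\over k}\,\|x\|_1,
\end{equation}
{\sl where $c_1$ is an absolute constant.}
\end{quote}

\subsection{Main result}
We say that a randomized algorithm {\sl separates} two classes of rational matrices if, on every sufficiently large matrix from either class, it names the class correctly with probability at least $2/3$. It suffices to consider matrices whose entries have $O(1)\ln n$ bits.
\begin{theorem}\label{main}
There is an absolute constant $\kappa$ such that rETH implies the following.
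\begin{itemize}
\item[(i)] For every $\epsilon\in(0,1/2)$ and $c\ge1$ there is $C$ such that, among $m\times n$ matrices with $m^2\le n\le m^C$, no algorithm with running time $O(n^c)$ separates the $\kappa$-regular ones from the $m^{1/2+\epsilon}$-degenerate ones.
\item[(ii)] Statement (i) also holds for separating the $m/(\kappa\ln n)$-good matrices from the $m^\epsilon$-degenerate ones.
\item[(iii)] Among matrices with $\ln^5n\le m\le\sqrt n$, no polynomial time algorithm separates the $\kappa$-regular ones from the $\kappa\sqrt m\ln n$-degenerate ones.
\end{itemize}
\end{theorem}
{\bf Proof.} In each case we convert a formula with $N$ clauses, $N$ large, into a constraint system, and then into the matrix $A$ of Section \ref{rows}. We choose the parameters so that $A$ is in the second class if the formula is satisfiable, and in the first class if the formula is unsatisfiable and (\ref{dev}) holds. A separating algorithm then decides satisfiability with probability at least $0.66$, and it remains to bound the running time.

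In (i) and (iii) we take $t=k^2$ and $\rho=\rho(5k^3)$, and
\begin{equation}\label{choice}
m=\hbox{the largest power of $4$ not exceeding }k^2\rho^{-2}\ln n.
\end{equation}
Then $1/k\le\rho/k\le\sqrt{(\ln n)/m}$. Also $\|x\|_2\le\|x\|_{t,2}+\|x\|_1/k$, since all entries beyond the $t$ largest are at most $\|x\|_1/t$ in magnitude. So (\ref{master}) with $p=2$ gives (\ref{reg}) for any $\kappa\ge2c_1+1$. By (\ref{dev}), the columns of $A$ have norms at most $2$ when $m\ge c_0^2\ln n$. Thus $\kappa$-regularity in the unsatisfiable case follows from the two inequalities
\begin{equation}\label{need}
\rho\le\gamma k/2,\qquad m\ge c_0^2\ln n.
\end{equation}

(i) Fix $\sigma=\sigma(\epsilon)$ such that $(2-{14\over\sigma-1})({1\over2}+\epsilon)\ge1$; in particular, $\sigma>15$. Let $r$ be a large prime, independent of $N$. Apply {\bf P1} with $K=r^2$, and let $k$ be the least power of $4$ with $k\ge2^{N/r^{5/2}}$. The alphabet then has at most $k^r$ elements, so Proposition \ref{encode} applies. For large $N$, (\ref{rho}) gives $\rho\le k^{7/(\sigma-1)}$. Hence
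$$
k^{2-14/(\sigma-1)}\le m\le k^3.
$$
It follows that $k\le m^{1/2+\epsilon}$ and that (\ref{need}) holds. By (\ref{size}), $m^2\le n\le m^C$ with $C=6\sigma r^2$, and
\begin{equation}\label{time}
\log_2n\le6\sigma r^2\left(Nr^{-5/2}+2\right)\le7\sigma N/\sqrt r.
\end{equation}
The reduction followed by an $O(n^c)$ algorithm therefore runs in time $2^{O(1)c\sigma N/\sqrt r}$. If $r$ is large enough in terms of $c$, $\sigma$ and $\beta$, this contradicts rETH.

(ii) Let $\nu=\lceil1/\epsilon\rceil$ and $\sigma=4\nu+5$. Choose the constraint system, $r$ and $k$ as in (i), and put $m=k^\nu$ and $t=\lfloor m/(\kappa\ln n)\rfloor$. Then $k\le m^\epsilon$ and $m^2\le n\le m^{6\sigma r^2}$. For large $N$ we have $\rho=\rho(5tk)\le\rho(5k^{\nu+1})\le k^{2/3}$. In the unsatisfiable case, (\ref{master}) with $p=1$ gives
$$
\|x\|_{t,1}\le c_1\left(\kappa^{-1/2}+k^{-1/3}\right)\|x\|_1\quad\hbox{for all }x\in\Ker A.
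$$
If $\kappa\ge16c_1^2$, then $A$ is $t$-good by (\ref{nsp}). The bound (\ref{time}) still holds, and we conclude as in (i).

(iii) Apply {\bf P2}. Let $N'=N\ln^{O(1)}N\ge N$ bound the numbers of variables and constraints. Choose a prime $r\in[(N')^{1/3},3(N')^{1/3}]$, let $k$ be the least power of $4$ with $k\ge(N')^3$, and let $\sigma=\lceil\ln k\rceil$. Group the variables into at most $r^2$ blocks of size at most $r$, and treat each block as one variable. The new alphabet has at most $k^r$ elements, so Proposition \ref{encode} applies.

For $T=5k^3$ and large $N$ we have $3Tr\sigma\le k^4$. Hence $d(T)\le O(1)\sigma$ and $\rho\le O(1)(\sigma r)^3$. By (\ref{size}), $\ln n$ is within absolute constant factors of $(\sigma r)^2$. Therefore
$$
\rho\le O(1)\ln^{3/2}n,\qquad N^{2/3}\le\ln n\le N^{0.7}.
$$
Now (\ref{choice}) gives $k\le O(1)\sqrt m\ln n$, which is at most $\kappa\sqrt m\ln n$ if $\kappa$ is large enough. Since $k\ge N^3$, we also get $m\ge N^4$. This yields (\ref{need}) and $m\ge\ln^5n$, while $m\le k^3\le\sqrt n$. A polynomial time separating algorithm would decide satisfiability in time $2^{O(N^{0.7})}$, contrary to rETH. \qed

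\paragraph{Discussion.} Consider any polynomial time test which accepts a pair $(A,s)$ only if $A$ is $s$-good, or even only if $A$ is not $s$-degenerate. Under rETH, Theorem \ref{main}(i) provides infinitely many $\kappa$-regular matrices, with $n$ polynomial in $m$, on which the test rejects $s=m^{1/2+\epsilon}$. Yet these matrices are $s$-good for $s$ of the optimal order $m/\ln n$. This answers the question posed in the Introduction.

The theorem has three limitations. First, it concerns guarantees which hold for all regular matrices, and says nothing against better certificates for specially designed ones. Second, the exponent $C$ depends on $c$ and $\epsilon$, so the regime $n=O(1)m$ is not covered. Third, (\ref{reg}) is a one-sided inequality. It suffices for recovery, but we do not prove the corresponding statement for the two-sided Restricted Isometry Property.

\subsection{Approximation and synthesis}
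Let $s_*(A)$ be the largest $s$ for which $A$ is $s$-good, and let
$$
R(A)=\max\{\|x\|_2:\;Ax=0,\;\|x\|_1\le1\}.
$$
The quantity $\sqrt n\,R(A)$ is the $\ell_1$--$\ell_2$ distortion of $\Ker A$.
\begin{proposition}\label{approx}
Assume rETH and let $\epsilon>0$. For $m\times n$ matrices with $n\ge2m$, no randomized polynomial time algorithm approximates $s_*(A)$ or the spark of $A$ within the factor $m^{1-\epsilon}$, or $R(A)$ within the factor $m^{1/4-\epsilon}$. On the other hand, unconditionally,
$$
\alpha(A)\le R(A)\le\sqrt2\,m^{1/4}\alpha(A).
$$
\end{proposition}
{\bf Proof.} We may assume $\epsilon<1/2$. An $s$-good matrix has spark greater than $2s$. An $s$-degenerate matrix has spark at most $2s$ and $s_*(A)<s$. So the first two claims follow from Theorem \ref{main}(ii), applied with $\epsilon/2$, since there $\ln n\le C\ln m$. Next, $R(A)\ge(2s)^{-1/2}$ for an $s$-degenerate matrix, and $R(A)\le\kappa\sqrt{(\ln n)/m}$ for a $\kappa$-regular one. So the third claim follows from Theorem \ref{main}(i). Finally, (\ref{dual}) and $\|x\|_2^2\le\|x\|_1\|x\|_\infty$ give $\alpha(A)\le R(A)\le\sqrt{\alpha(A)}$, and it remains to recall that $\alpha(A)\ge1/(2\sqrt m)$. \qed

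Both $s_*(A)$ and the spark are at most $m+1$, so all three exponents are exact. In terms of $n$, the same proof excludes every approximation factor $n^{o(1)}$. This exceeds the factors of \cite{BGLR,Bh}, which were obtained under weaker complexity assumptions.

We conclude with the synthesis problem. Let $m_*(A,s)$ be the least number of rows in an $s$-good row submatrix of $A$. The method of \cite{JKN} starts from a matrix $Y$ certifying (\ref{lp}). The number of rows it selects is bounded in terms of $\sum_i\|y_i\|_\infty\|a_i\|_\infty$, where $y_i$ and $a_i$ are the rows of $Y$ and $A$. The next result shows that no efficient method can offer a useful bound in terms of $m_*(A,s)$ instead.
\begin{proposition}\label{synth}
Assume rETH and let $\epsilon\in(0,1/2)$. Consider pairs $(A,s)$, where $A$ has $n$ columns and at most $2n$ rows, and $s\le n^\epsilon$. No randomized polynomial time algorithm separates the pairs with $m_*(A,s)\le O(1)s\ln n$ from those with $m_*(A,s)\ge n^{1-\epsilon}$, even when it is given a matrix $Y$ with $Y^TA=I_n$.
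\end{proposition}
The proof is given in Appendix \ref{appb}.

\appendix
\section{Proof of Lemma \ref{ode}}\label{appa}
Let $S=\partial_eQ$, where $\partial_i=\partial/\partial W_i$. For a polynomial $P$ in $W_0,...,W_e$, put
$$
\delta P=S\sum_{i<e}W_{i+1}\,\partial_iP-\Big(\sum_{i<e}W_{i+1}\,\partial_iQ\Big)\partial_eP.
$$
This is again a polynomial in $W_0,...,W_e$, and $\deg\delta P\le\deg P+d-1$. Suppose that $Q[\varphi]=0$. Differentiation gives
$$
S[\varphi]\,\varphi^{(e+1)}=-\sum_{i<e}\varphi^{(i+1)}(\partial_iQ)[\varphi].
$$
By the chain rule, it follows that $S[\varphi]\cdot(P[\varphi])'=(\delta P)[\varphi]$.

Define $R_0=W_0$ and $R_{j+1}=S\,\delta R_j-2jR_j\,\delta S$. Then $\deg R_{j+1}\le\deg R_j+2(d-1)$, which gives the degree bound. Relation (\ref{recon}) is trivial for $j=0$. If it holds for $j$, differentiate it and multiply by $S[\varphi]^2$ to get
$$
S[\varphi]^{2j+2}\varphi^{(j+1)}+2j\,(\delta S)[\varphi]\,S[\varphi]^{2j}\varphi^{(j)}=S[\varphi]\,(\delta R_j)[\varphi].
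$$
Substituting $S[\varphi]^{2j}\varphi^{(j)}=R_j[\varphi]$, we obtain (\ref{recon}) for $j+1$. No division was used, so the argument is valid in algebras with zero divisors. \qed

\section{Proof of Proposition \ref{synth}}\label{appb}
Let $\sigma=9$ and $\nu=\lceil1/\epsilon\rceil$. Given a formula, choose the constraint system, $r$ and $k$ as in the proof of Theorem \ref{main}(i). Let $B_0$ be the matrix of Proposition \ref{encode}, and let $n_0$ be its number of columns. For large $N$ we have $\rho:=\rho(5k^2)\le k^{2/3}$. Let $B$ be block-diagonal with $L=n_0^\nu$ copies of $B_0$. It has $n=n_0^{\nu+1}$ columns, and we have $L\ge n^{1-\epsilon}$ and $s:=k\le n^\epsilon$. Let $m$ be the least power of $4$ with $m\ge16c_1^2k\ln n$. Form $A_0=(mk)^{-1/2}GB$ as in Section \ref{rows}, and put
$$
A=\left[\begin{array}{c}A_0\\ I_n\end{array}\right],\qquad Y=\left[\begin{array}{c}0\\ I_n\end{array}\right].
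$$

If the formula is satisfiable, $\Ker A_0$ contains $L$ nonzero $2k$-sparse vectors with disjoint supports. A submatrix of $A$ with fewer than $L$ rows annihilates one of them, and so is not $k$-good. Thus $m_*(A,s)\ge L$.

Suppose that the formula is unsatisfiable. Let $x^j$ be the blocks of $x$, and let $t_j$ of the $k$ largest entries of $x$ lie in $x^j$. Apply (\ref{reB}), with $p=1$ and $t=t_j$, to each block with $t_j\ge1$. Since $\rho(\cdot)$ is nondecreasing and $\sum_j\sqrt{t_j}\,\|B_0x^j\|_2\le\sqrt k\,\|Bx\|_2$, the matrix $B$ satisfies (\ref{reB}) with $p=1$ and $t=k$. So with probability at least $0.99$ the matrix $A_0$ satisfies (\ref{master}) with these $p$ and $t$. In that case $\|x\|_{k,1}\le({1\over4}+c_1k^{-1/3})\|x\|_1$ on $\Ker A_0$. Hence $A_0$ is $k$-good, and $m_*(A,s)\le m\le O(1)s\ln n$.

By (\ref{time}), $\log_2n\le63(\nu+1)N/\sqrt r$. For large $r$, a polynomial time separating algorithm therefore contradicts rETH. \qed

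\end{document}
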